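\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{plain}
\newtheorem*{bootq}{Bootstrapping question}
\newtheorem*{mainres}{Main result}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\size}{\operatorname{size}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\vx}{\mathbf{x}}
\newcommand{\vy}{\mathbf{y}}
\newcommand{\vz}{\mathbf{z}}
\newcommand{\vw}{\mathbf{w}}
\newcommand{\va}{\mathbf{a}}
\newcommand{\ve}{\mathbf{e}}
\newcommand{\vzeta}{\boldsymbol{\zeta}}
\newcommand{\one}{\mathbf{1}}
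\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}

\title{Bootstrapping Hitting Sets for Formulas and\\ Branching Programs to Polynomial Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Algebraic formulas of size $s$ on $k$ variables have a trivial hitting set of size $(s+1)^k$. Kumar, Saptharishi and Tengse [SODA 2019] showed that an explicit hitting set of size $s^{k-\varepsilon}$, for a single constant $k$, yields explicit hitting sets of size $s^{\exp(\exp(O(\log^* s)))}$ for all formulas of size $s$, and likewise for algebraic branching programs. For general circuits in characteristic zero, Guo, Kumar, Saptharishi and Solomon [FOCS 2019] reached polynomial size. Their argument reuses intermediate results, and the question stayed open for formulas and branching programs.

We settle it for both models, in characteristic zero and over algebraically closed fields of every characteristic. In either model, explicit hitting sets of polynomial size exist if and only if some explicit family of constant-variate polynomials of degree $d$ requires size $d^{1+\varepsilon}$. We obtain a similar theorem for bounded depth.

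Our generator places a combinatorial design on the prime factors of the exponents, and so needs only a constant number of seed variables. To analyze it, we must extract high-order derivatives and roots of $k$-variate polynomials at a cost whose exponent is independent of $k$. For this, as in the multiplicity code decoder of Bhandari, Harsha, Kumar and Sudan, derivatives of equal order are glued with new variables $\vz$, which turns the multivariate problem into a univariate one over $\F(\vz)$.
\end{abstract}

\section{Introduction}

A nonzero polynomial of degree $s$ in $k$ variables cannot vanish on a whole grid $S^k$ with $|S|>s$. The grid is thus a \emph{hitting set}, of size $(s+1)^k$, for the $k$-variate polynomials that have algebraic formulas of size $s$. This argument uses nothing about the formula except its degree. Hitting sets of size $\poly(s)$ exist even when the number of variables is as large as $s$ \cite{HS80}, and constructing them explicitly is the black-box form of the polynomial identity testing problem.

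Agrawal, Ghosh and Saxena \cite{AGS19} discovered that a modest improvement on the grid, for very few variables, can be \emph{bootstrapped} into a large improvement for many variables. Kumar, Saptharishi and Tengse \cite{KST19} then showed that any constant saving in the exponent is enough, for formulas, for algebraic branching programs (ABPs) and for circuits. The resulting hitting sets have size $s^{\exp(\exp(O(\log^* s)))}$, which is not quite polynomial. This led them to the following question.

\begin{bootq}
Fix an algebraic model. Suppose that for some constants $k$ and $\varepsilon>0$, and all large $s$, the $k$-variate polynomials of size and degree at most $s$ have an explicit hitting set of size $s^{k-\varepsilon}$. Do the $s$-variate polynomials of size and degree at most $s$ have an explicit hitting set of size $\poly(s)$?
\end{bootq}

Guo, Kumar, Saptharishi and Solomon \cite{GKSS19} gave a positive answer for general circuits in characteristic zero. As they point out, their proof needs the full strength of circuits and does not apply to formulas or ABPs. In this paper we answer the question for those two models (see Theorem~\ref{thm:boot} for the formal statement).

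\begin{mainres}
Over every field of characteristic zero and every algebraically closed field, the bootstrapping question has a positive answer for formulas and for ABPs.
\end{mainres}

Since ABPs and symbolic determinants simulate each other with polynomial overhead, the conclusion for ABPs is a polynomial-time black-box identity test for symbolic determinants. The main result follows from a new conversion of hardness into hitting sets, so we first recall what is known about such conversions.

\subsection{Hitting sets and algebraic hardness}

A set $\cH\subseteq\F^n$ is a hitting set for a class of $n$-variate polynomials if every nonzero member of the class is nonzero at some point of $\cH$. A nonzero polynomial that vanishes on $\cH$ lies outside the class, so small hitting sets give lower bounds \cite{HS80,Agr05}.

In the other direction, Kabanets and Impagliazzo \cite{KI04} adapted the generator of Nisan and Wigderson \cite{NW94} to turn hard polynomials into hitting sets for circuits. Their argument applies to other models once these are known to be closed under taking roots. Such closure was proved for ABPs by Sinhababu and Thierauf \cite{ST21}, and for formulas and bounded-depth circuits by Bhattacharjee, Kumar, Rai, Ramanathan, Saptharishi and Saraf \cite{BKRRSS25}. However, this generator has $\Omega(\log s)$ seed variables, and it gives hitting sets of size $s^{O(\log s)}$ even from exponential hardness.

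Guo et al.\ \cite{GKSS19} obtained polynomial size by starting from a polynomial with a constant number of variables and growing degree. In positive characteristic, Andrews \cite{And20} obtained size $s^{\exp(\exp(O(\log^* s)))}$ from a similar assumption. Both results require hardness against general circuits, even if one only wants to hit formulas.

\subsection{Our results}

Throughout, $\F$ is a fixed field that has characteristic zero or is algebraically closed. The size of a formula is its number of leaves, and the size of an ABP is its number of edges. \emph{Explicit} means computable by a deterministic Turing machine in time polynomial in the size or degree parameter. Section~\ref{sec:prelim} gives the details.

In both models, a polynomial of degree $d$ has size at least $d$. Our first theorem says that any polynomial improvement on this bound gives a complete derandomization.

\begin{theorem}[Hitting sets from superlinear hardness]\label{thm:main}
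Fix the model to be formulas or ABPs, and let $k\ge1$ and $0<\varepsilon\le1$ be constants. Suppose that $\{P_d\}$ is an explicit family of $k$-variate polynomials, where $P_d$ has individual degree less than $d$ and requires size at least $d^{1+\varepsilon}$ for all large $d$. Then the $s$-variate polynomials of size at most $s$ have an explicit hitting set of size $\poly(s)$.
\end{theorem}

The hypothesis is also necessary, and this gives the main result.

\begin{theorem}[Bootstrapping to polynomial size]\label{thm:boot}
Fix the model to be formulas or ABPs. The following are equivalent.
\begin{enumerate}
\item The $s$-variate polynomials of size at most $s$ have explicit hitting sets of size $\poly(s)$.
\item For some constants $k\ge1$ and $0<\varepsilon\le1$, and all large $s$, the $k$-variate polynomials of size at most $s$ have an explicit hitting set of size at most $s^{k-\varepsilon}$.
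\item The hypothesis of Theorem~\ref{thm:main} holds for some constants $k$ and $\varepsilon$.
\end{enumerate}
\end{theorem}

Our reduction has a constant number of stages, in contrast to the $O(\log^* s)$ stages of \cite{AGS19,KST19}. It therefore also applies in bounded depth.

\begin{theorem}[Bounded depth]\label{thm:depth}
For all $k\ge1$ and $0<\varepsilon\le1$ there is a constant $c$ such that the following holds for every constant $D\ge1$. If statement 2 or statement 3 of Theorem~\ref{thm:boot} holds with these $k,\varepsilon$ for formulas of depth $cD$, then formulas and circuits of depth $D$ have explicit hitting sets of polynomial size.
\end{theorem}

\subsection{Further discussion and open problems}

We have not tried to optimize the exponent of the final hitting set, which depends on $k$ and $\varepsilon$. Two further questions remain.

\begin{description}
\item[Fixed finite fields:] To hit formulas over $\F_2$, we need the hypothesis over $\overline{\F}_2$. This is because the analysis interpolates over large sets of constants. It would be interesting to assume hardness over $\F_2$ alone.
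\item[Multivariate hardness:] The hypothesis of Theorem~\ref{thm:main} implies an exponential lower bound for an explicit multilinear polynomial. We do not know whether such a bound by itself gives hitting sets of polynomial size.
\end{description}

\subsection*{Organization}
Section~\ref{sec:overview} outlines the argument and Section~\ref{sec:prelim} collects preliminaries. Section~\ref{sec:few} contains the new generator, which handles polynomials in logarithmically many variables. Section~\ref{sec:many} reduces the general case to this one and proves the three theorems. Both sections use a bound on the size of roots, which we prove in Section~\ref{sec:roots}.

\section{Proof overview}\label{sec:overview}

\subsection{Background and motivation for our generator}

Conversions of hardness into hitting sets usually have three steps.
\begin{description}
\item[Step 1: Generator.] From the hard polynomial $P$, build polynomials $G_1,\dots,G_n$ in a few seed variables.
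\item[Step 2: Equation.] From a small $C\neq0$ with $C(G_1,\dots,G_n)=0$, derive a small equation satisfied by $P$.
\item[Step 3: Solution.] Solve the equation, and conclude that $P$ is not hard after all.
\end{description}
The hitting set is the image of a grid under the generator. For it to have polynomial size, we want a constant number of seed variables.

In \cite{KI04}, each $G_i$ is $P$ applied to a different subset of the seed, and this forces $\log n$ seed variables. In \cite{GKSS19} the seed is of constant length, but the equation is a differential equation. It is solved in about $\deg P$ consecutive steps, each of which uses the earlier results many times. A formula or an ABP must recompute these results, and the cost multiplies at every step.

Our handling of derivatives resembles the way Bhandari, Harsha, Kumar and Sudan \cite{BHKS21} decode multivariate multiplicity codes. They replace the many derivatives of order $i$ by one \emph{glued derivative}
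\[
\Delta_i(f)=\sum_{\|\ve\|_1=i}\vz^{\ve}\,\partial_{\ve}f ,
\]
and then run a univariate argument over $\F(\vz)$. (The same operators define the generator of \cite{GKSS19}.) For us, gluing controls size. A $k$-variate polynomial of individual degree less than $d$ has up to $d^k$ nonzero derivatives, but at most $kd$ nonzero glued derivatives, and each of these comes from a univariate interpolation. If we work only with glued derivatives, then Steps 2 and 3 cost a factor $d^{O(1)}$ \emph{with an exponent independent of $k$}. So it is enough to find a generator whose equation saves a factor $d^{\Omega(k)}$, and then to take $k$ large.

\subsection{Theorem~\ref{thm:main} for logarithmically many variables}

\subsubsection*{A design in the exponents}
Take $k=1$ for now. Let $M\approx\sqrt d$ be a product of distinct primes, and split it in $n$ very different ways as $M=a_ib_i$. Since $a_i$ and $b_i$ are coprime, each $e<d$ can be written as $a_i^2\varphi+b_i^2\psi-M^2$ with small $\varphi,\psi\ge0$. We form $G_i(y,y')$ by replacing each monomial $x^e$ of $P$ by $y^{a_i\varphi}y'^{\,b_i\psi}$.

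On the curve $(x^{a_i},x^{b_i})$, the polynomial $G_i$ equals $x^{M^2}P(x)$. For $j\ne i$, all exponents of $G_j$ on this curve have a large common divisor, namely the product of the primes on which the two splittings disagree. After dividing it out we are left with a polynomial of degree less than $d^{9/10}$, which we call a \emph{child} of $P$. The same happens on each translate $(x^{a_i},wx^{b_i})$. Doing this in all $k$ variables takes us from $d^k$ coefficients to about $d^{9k/10}$, with only $2k$ seed variables.

\subsubsection*{Finding an equation}
The hybrid argument of \cite{NW94,KI04} gives an equation for $G_i$ in terms of $G_1,\dots,G_{i-1}$. It is nontrivial on a general translate, but it may become trivial at $\vw=\one$, which is where we can read off $P$. We therefore take its first nonzero glued derivative in $\vw$ at $\one$. This is a nontrivial equation for $P$, and it is a linear combination of $d^{O(1)}$ copies of $C$ applied to children.

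\subsubsection*{Solving the equation}
The glued derivatives of a root are the coefficients of a univariate power series over $\F[\vz]$. This series has a closed form in terms of the equation. It follows that $\size(P)$ is at most $d^{O(1)}$ times the largest size of a child.

We then apply the generator to the children as well, to their children, and so on. This recursion follows an idea of Impagliazzo, Shaltiel and Wigderson \cite{ISW99} from the Boolean setting. After $O(\log k)$ rounds the polynomials have only $O(d)$ coefficients. The exponents lost in the rounds form a geometric series, so if all these generators fail, then $\size(P)\le d^{c}$ for an absolute constant $c$.

\subsection{Theorem~\ref{thm:main} in general}
The design uses $\Omega(\log n)$ distinct primes, whose product is superpolynomial in $n$. For this reason we first reduce the number of variables to $O(\log s)$, by a single application of the generator of \cite{KI04}. Finally, writing exponents in a smaller base, as in \cite{GKSS19,And20}, turns hardness $d^{1+\varepsilon}$ into hardness above $d^c$. This increases $k$, which is harmless because $c$ does not depend on $k$.

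\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
\begin{itemize}
\item Logarithms are in base $2$, and $[n]=\{1,\dots,n\}$. Degree bounds such as $d$ may be real numbers.
\item Bold letters are tuples. For an exponent vector $\ve$ we write $\vx^{\ve}=\prod_l x_l^{e_l}$. For an integer $a$ we write $\vx^a=(x_1^a,\dots,x_k^a)$ and $\vw\vx^a=(w_1x_1^a,\dots,w_kx_k^a)$.
\item We let $p$ be the characteristic of $\F$ if it is positive, and $p=1$ otherwise. The largest power of $p$ that is at most $s$ is denoted $q(s)$. In characteristic zero, every ``power of $p$'' below equals $1$.
\item The field $\F$ is infinite, and $\gamma\mapsto\gamma^Q$ is an automorphism of $\F$ for every power $Q$ of $p$.
\item The constants $c_0,c_1,c_2$ are absolute positive integers.
\end{itemize}

A family $\{P_d\}$ or $\{\cH_s\}$ is \emph{explicit} if a deterministic Turing machine prints the coefficients of $P_d$ in time $\poly(d)$, or the points of $\cH_s$ in time $\poly(s)$. The printed elements lie in $\Q$ in characteristic zero. Otherwise they lie in a finite extension of $\F_p$, given by an irreducible polynomial. For fixed $p$, extensions of any given degree and embeddings between them can be found in deterministic polynomial time \cite{Sho90,Ber70}, so we enlarge such fields without comment.

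\subsection{Formulas and branching programs}
A \emph{formula} is a tree of sum and product gates of unbounded fan-in, whose leaves are variables or constants. An \emph{ABP} is a directed acyclic multigraph with a source and a sink, whose edges are labelled by variables or constants. It computes the sum, over all source-to-sink paths, of the product of the labels.

We fix one of the two models and write $\size(f)\ge1$ for the least number of leaves, or of edges, needed to compute $f$. Statements about depth refer to the formula model.

\begin{proposition}[Basic properties of size]\label{prop:size}\leavevmode
\begin{enumerate}
\item $\deg f\le\size(f)$.
\item $\size(f+g)$ and $\size(fg)$ are at most $\size(f)+\size(g)$. Hence ABP size is at most formula size, and a sum of $N\ge1$ terms of degree at most $e$ has size at most $N(e+1)$, in depth $2$.
\item $\size(g(f_1,\dots,f_r))\le\size(g)\cdot\max_i\size(f_i)$, and the depths add.
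\item Applying an automorphism of $\F$ to the coefficients changes neither size nor depth.
\end{enumerate}
\end{proposition}
\begin{proof}
Item 1 is immediate. For item 2, join two formulas by a gate, or two ABPs in parallel or in series. For item 3, replace each leaf or edge labelled by the $i$-th variable with a copy of $f_i$. For item 4, apply the automorphism to every constant.
\end{proof}

In positive characteristic, solving an equation will give only a power of the solution. We deal with this by the following decomposition, which Andrews \cite{And20} also uses for circuits.

\begin{lemma}\label{lem:pieces}
Let $Q$ be a power of $p$. Define the \emph{$Q$-pieces} $P_\alpha$ of a $k$-variate polynomial $P$ by
\[
P(\vx)=\sum_{\alpha\in\{0,\dots,Q-1\}^k}\vx^\alpha P_\alpha(\vx^Q).
\]
Then $\size(P)\le Q^k\bigl(kQ+\max_\alpha\size(P_\alpha^Q)\bigr)$, with an increase of $O(1)$ in depth.
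\end{lemma}
\begin{proof}
The polynomial $P_\alpha(\vx^Q)$ is obtained from $P_\alpha(\vx)^Q$ by taking the $Q$-th root of each coefficient. Now use items 4 and 2 of Proposition~\ref{prop:size}.
\end{proof}

\subsection{Hasse derivatives and glued derivatives}

\begin{definition}\label{def:glue}
The \emph{Hasse derivative} $\partial_\ve f$ of $f\in\F[\vx]$ is the coefficient of $\vz^\ve$ in $f(\vx+\vz)$. The \emph{glued derivative} of order $i$ is $\Delta_i(f)=\sum_{\|\ve\|_1=i}\vz^\ve\partial_\ve f$. Equivalently, for every point $\va$,
\[
f(\va+t\vz)=\sum_{i\ge0}\Delta_i(f)(\va)\,t^i\qquad\text{in }\F[\vz][t].
\]
\end{definition}

Hasse derivatives satisfy the product rule $\partial_\ve(fg)=\sum_{\ve'+\ve''=\ve}\partial_{\ve'}f\cdot\partial_{\ve''}g$. If $S\subseteq\F$ is finite and $|S|>\deg f$, then interpolation in $t$ gives constants $\theta_t\in\F$, depending only on $S$ and $i$, with
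\begin{equation}\label{eq:interp}
\Delta_i(f)(\va)=\sum_{t\in S}\theta_t\,f(\va+t\vz).
\end{equation}
The number of terms does not depend on the number of variables. All of this remains true when the coefficients of $f$ are polynomials in further variables.

\subsection{Computing over polynomial rings}

Fix a parameter $E\ge2$. Call a polynomial map over $\F$ \emph{shallow} if it has $E^{O(1)}$ inputs and outputs, and each output has a formula of size $E^{O(1)}$ and depth $O(1)$. All implied constants here are absolute. Affine maps with $E^{O(1)}$ inputs and outputs are shallow, and so is a composition of $O(1)$ shallow maps.

\begin{lemma}\label{lem:shallow}
Let $K=\F[\vz]$. Represent polynomials over $K$, in at most two variables and of degree $E^{O(1)}$, by their arrays of coefficients. The following operations are performed by shallow maps:
\begin{enumerate}
\item multiplying two polynomials;
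\item given $U$ with constant term $1$, computing the coefficients of the power series $1/U$ up to total degree $N=E^{O(1)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Evaluation on a grid of $E^{O(1)}$ points of $\F^2$, and interpolation from such a grid, are $\F$-linear maps. For item 1, evaluate, multiply pointwise and interpolate. For item 2, note that $1/U$ agrees with the polynomial $\sum_{j=0}^N(1-U)^j$ up to degree $N$. Evaluate $U$, apply $u\mapsto\sum_{j=0}^N(1-u)^j$ pointwise, and interpolate.
\end{proof}

\section{Hitting sets for logarithmically many variables}\label{sec:few}

This section proves the following theorem. The essential point is that $c_2$ does not depend on $k$.

\begin{theorem}\label{thm:few}
There is an absolute constant $c_2\ge2$ such that for every $k\ge2$ there is an integer $\kappa$ with the following property. Let $s$ be large enough in terms of $k$, and let $d\ge s^\kappa$ and $n=\lfloor\log s\rfloor$. Given a $k$-variate polynomial $P$ of individual degree less than $d$, one can compute in polynomial time a set $\cH\subseteq\F^n$ of size $d^{O(k)}$ such that:
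\begin{quote}
if a nonzero $n$-variate polynomial $C$ of size at most $s$ vanishes on $\cH$, then $\size(P)\le d^{c_2}$.
\end{quote}
If the formula for $C$ has depth $D\ge1$, then the formula for $P$ has depth $O(D\log k)$.
\end{theorem}

Here and below, $k$ is a constant, and polynomial time means polynomial in $d$ and the bit length of the coefficients of $P$.

\subsection{A design in the exponents}

\begin{lemma}\label{lem:design}
Let $d$ be large enough and let $n\le\log d$. In time $\poly(d)$ one can compute a positive integer $M$ with $d\le M^2\le d^2/2$, factorizations $M=a_ib_i$ for $i\in[n]$, divisors $g_{ij}$ of $M$ for $i\ne j$, and nonnegative integers $\varphi_i(e),\psi_i(e),\chi_{ij}(e)$ for all integers $0\le e<d$, such that
\begin{enumerate}
\item $a_i\varphi_i(e)\le d^2$ and $b_i\psi_i(e)\le d^2$;
\item $a_i^2\varphi_i(e)+b_i^2\psi_i(e)=M^2+e$;
\item for $i\ne j$, we have $a_ia_j\varphi_j(e)+b_ib_j\psi_j(e)=g_{ij}\chi_{ij}(e)$ and $\chi_{ij}(e)<d^{9/10}$.
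\end{enumerate}
\end{lemma}
\begin{proof}
Let $m=\lceil10\log\log d\rceil$ and $B=\lceil d^{1/(4m)}\rceil$.

\paragraph{The factorizations.}
A Hamming ball of radius $m/4$ in $\{0,1\}^m$ has at most $2^{0.82m}$ points, and $2^{0.18m}\ge n$. A greedy search therefore finds words $\sigma_1,\dots,\sigma_n\in\{0,1\}^m$ at pairwise distance at least $m/4$. As $d$ grows, $B$ exceeds every fixed power of $m$. So by the prime number theorem the interval $[B,2B]$ contains $2m$ distinct primes. Name them $r_{l,\beta}$ for $l\in[m]$ and $\beta\in\{0,1\}$, and put
\[
a_i=\prod_{l\in[m]}r_{l,\sigma_i(l)},\qquad b_i=\prod_{l\in[m]}r_{l,1-\sigma_i(l)},\qquad M=\prod_{l,\beta}r_{l,\beta}.
\]
Then $a_ib_i=M$ and $\gcd(a_i,b_i)=1$. Moreover,
\[
d\le B^{4m}\le M^2\le(2B)^{4m}\le2^{8m}d .
\]
Since $2^{8m}=(\log d)^{O(1)}$, we have $M^2\le d^2/2$ for large $d$.

\paragraph{Items 1 and 2.}
Let $\varphi_i(e)$ be the integer in $[0,b_i^2)$ with $a_i^2\varphi_i(e)\equiv e\pmod{b_i^2}$, and set
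\[
\psi_i(e)=\frac{M^2+e-a_i^2\varphi_i(e)}{b_i^2}.
\]
This is an integer, and item 2 holds. From $a_i^2\varphi_i(e)<M^2$ and $e<M^2$ we get $0<\psi_i(e)<2a_i^2$. Hence $a_i\varphi_i(e)$ and $b_i\psi_i(e)$ are at most $2M^2\le d^2$.

\paragraph{Item 3.}
Fix $i\ne j$, and let $X=\gcd(a_i,b_j)$ and $Y=\gcd(a_j,b_i)$. Each contains one prime for every position where $\sigma_i$ and $\sigma_j$ differ, so $X,Y\ge B^{m/4}\ge d^{1/16}$. Also $a_i/a_j=X/Y=b_j/b_i$. Put $g_{ij}=XY$. It divides each of $M$, $a_ia_j$ and $b_ib_j$, so the equation in item 3 defines a nonnegative integer $\chi_{ij}(e)$. Finally,
\[
\chi_{ij}(e)<\frac{a_ia_jb_j^2+2b_ib_ja_j^2}{XY}
=\frac{M^2}{XY}\Bigl(\frac XY+\frac{2Y}X\Bigr)
=\frac{M^2}{Y^2}+\frac{2M^2}{X^2}\le3\cdot2^{8m}d^{7/8}.
\]
This is less than $d^{9/10}$ for large $d$.
\end{proof}

\subsection{The generator}\label{sec:gen}

Until Section~\ref{sec:together}, we assume only that $s$ is large in terms of $k$ and that $d\ge s$. Let $n=\lfloor\log s\rfloor$, take the design of Lemma~\ref{lem:design}, and fix $S\subseteq\F$ with $|S|=\lfloor d^5\rfloor+1$. In characteristic zero we take $S$ to be an initial segment of the integers.

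\begin{definition}\label{def:gen}
Let $P=\sum_\ve P_\ve\,\vx^\ve$, with $P_\ve\in\F$, be $k$-variate of individual degree less than $d$. For $j\in[n]$ define
\[
G_j(\vy,\vy')=\sum_\ve P_\ve\prod_{l=1}^k y_l^{\,a_j\varphi_j(e_l)}\,(y'_l)^{\,b_j\psi_j(e_l)}.
\]
Let $\cH(P)\subseteq\F^n$ be the image of $S^{2k}$ under $(G_1,\dots,G_n)$. For $i\ne j$ and $\vw\in\F^k$ define
\[
P_{i,j,\vw}(\vx)=\sum_\ve P_\ve\prod_{l=1}^k w_l^{\,b_j\psi_j(e_l)}\,x_l^{\,\chi_{ij}(e_l)}.
\]
The \emph{children} of $P$ are the polynomials $P_{i,j,\one+t\vzeta}$ with $i\ne j$, $t\in S$ and $\vzeta\in S^k$.
\end{definition}

The set $\cH(P)$ and the list of children have size $d^{O(k)}$ and can be computed in polynomial time. Write $\pi=(x_1\cdots x_k)^{M^2}$. By Lemma~\ref{lem:design}, each $G_j$ has degree at most $2kd^2$, each child has individual degree less than $d^{9/10}$, and
\begin{align}
G_i(\vx^{a_i},\vx^{b_i})&=\pi\cdot P(\vx),\label{eq:diag}\\
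G_j(\vx^{a_i},\vw\vx^{b_i})&=P_{i,j,\vw}(\vx^{g_{ij}})\qquad(j\ne i).\label{eq:off}
\end{align}

\subsection{A failure of the generator gives an equation}

\begin{lemma}\label{lem:equation}
Suppose that a nonzero $n$-variate polynomial $C$ of size at most $s$ vanishes on $\cH(P)$. Then there is a nonzero polynomial $A(\vx,v)$, of total degree at most $d^6$ and degree at most $s$ in $v$, such that $A(\vx,P(\vx))=0$. It has the form
\begin{equation}\label{eq:A}
A(\vx,v)=\sum_{t\in S}\theta_t\,C\bigl(R_{t,1}(\vx^{g_{i1}}),\dots,R_{t,i-1}(\vx^{g_{i,i-1}}),\ \pi v,\ \gamma_{i+1},\dots,\gamma_n\bigr),
\end{equation}
where $i\in[n]$, the $\theta_t$ and $\gamma_j$ lie in $\F$, and the $R_{t,j}$ are children of $P$.
\end{lemma}
\begin{proof}
The polynomial $C(G_1,\dots,G_n)$ has degree at most $2kd^3<|S|$ and vanishes on $S^{2k}$. Hence it is zero.

\paragraph{The hybrid argument.}
Let $i$ be the least index such that $C(G_1,\dots,G_i,u_{i+1},\dots,u_n)=0$, where the $u_j$ are variables. Since $C\ne0$, we have $i\ge1$. As $\F$ is infinite, there are constants $\gamma_j$ for which
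\[
A_0(\vy,\vy',v)=C(G_1,\dots,G_{i-1},v,\gamma_{i+1},\dots,\gamma_n)
\]
is nonzero. This polynomial vanishes at $v=G_i$. With $\vw$ a tuple of variables, put
\[
A_1(\vx,\vw,v)=A_0(\vx^{a_i},\vw\vx^{b_i},v),\qquad H(\vx,\vw)=G_i(\vx^{a_i},\vw\vx^{b_i}).
\]
The substitution sends distinct monomials to distinct monomials, so $A_1\ne0$. We also have $A_1(\vx,\vw,H)=0$, $\deg_vA_1\le s$, and $\deg A_1\le s\cdot2kd^2(d+1)\le d^5$.

\paragraph{The first nonzero glued derivative.}
Expand in the $\vw$ variables at the point $\one$:
\[
A_1(\vx,\one+t\vz,v)=\sum_{\nu\ge0}\Delta_\nu(\vx,\vz,v)\,t^\nu .
\]
The left side is nonzero, so there is a least $\nu$ with $\Delta_\nu\ne0$. Substitute $v=H(\vx,\one+t\vz)$, which makes the left side zero. Divide by $t^\nu$ and set $t=0$. By \eqref{eq:diag} we have $H(\vx,\one)=\pi P$, and so
\[
\Delta_\nu(\vx,\vz,\pi P(\vx))=0 .
\]
The degree of $\Delta_\nu$ in $\vz$ is $\nu<|S|$. Hence $\Delta_\nu(\vx,\vzeta,v)\ne0$ for some $\vzeta\in S^k$. Define
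\[
A(\vx,v)=\Delta_\nu(\vx,\vzeta,\pi v).
\]
Then $A\ne0$ and $A(\vx,P)=0$. Its degree in $v$ is at most $s$, and its total degree is at most $d^5+skM^2\le d^6$.

By \eqref{eq:interp}, $A=\sum_{t\in S}\theta_tA_1(\vx,\one+t\vzeta,\pi v)$. By \eqref{eq:off}, this is \eqref{eq:A} with $R_{t,j}=P_{i,j,\one+t\vzeta}$.
\end{proof}

\subsection{Solving the equation}

We need the following bound on the size of a root. It is proved in Section~\ref{sec:roots}.

\begin{theorem}[Roots at linear cost]\label{thm:root}
There is an absolute constant $c_0$ with the following property. Let $2\le s\le E$. Let $A(\vx,v)$ be a nonzero polynomial, in any number of variables, of total degree at most $E$ and degree at most $s$ in $v$. If $h\in\F[\vx]$ satisfies $A(\vx,h)=0$, then
\[
\size\bigl(h^{q(s)}\bigr)\le E^{c_0}\cdot\size(A).
\]
The depth increases by $O(1)$.
\end{theorem}

\begin{remark}
Theorem~\ref{thm:root} is a form of the closure results in \cite{ST21,BKRRSS25}. We include a proof because the recursion needs the bound to be \emph{linear} in $\size(A)$. A bound such as $\size(A)^2$ would lose more in each round than the passage to children gains.
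\end{remark}

\begin{lemma}\label{lem:round}
There is an absolute constant $c_1$ such that, under the hypothesis of Lemma~\ref{lem:equation}, every power $Q$ of $p$ satisfies
\[
\size\bigl(P^{\,q(s)Q}\bigr)\le(Qd)^{c_1}\cdot\max\{\size(R^Q):R\text{ is a child of }P\}.
\]
If the formula for $C$ has depth $D$, the depth increases by $D+O(1)$.
\end{lemma}
\begin{proof}
Let $L$ be the maximum in the statement, and take $A$ from Lemma~\ref{lem:equation}. Since $Q$ is a power of $p$, we can write $A(\vx,v)^Q=\tilde A(\vx,v^Q)$. The polynomial $\tilde A$ is nonzero, has total degree at most $Qd^6$ and degree at most $s$ in its last variable, and satisfies $\tilde A(\vx,P^Q)=0$.

Let $\tilde C$ be $C$ with each coefficient raised to the power $Q$. It has the same size and depth as $C$. Raising \eqref{eq:A} to the power $Q$ gives
\[
\tilde A(\vx,v)=\sum_{t\in S}\theta_t^Q\,\tilde C\bigl(R^Q_{t,1}(\vx^{g_{i1}}),\dots,R^Q_{t,i-1}(\vx^{g_{i,i-1}}),\ \pi^Qv,\ \gamma_{i+1}^Q,\dots,\gamma_n^Q\bigr).
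\]
We have $g_{ij}\le M\le d$. So by Proposition~\ref{prop:size},
\[
\size(\tilde A)\le|S|\bigl(1+s\cdot\max\{dL,\ kQd^2+1\}\bigr)\le(Qd)^9L .
\]
The depth of this formula exceeds that of the formulas for the $R^Q$ by $D+O(1)$. Now apply Theorem~\ref{thm:root} with $E=Qd^6$ and $h=P^Q$. The lemma follows with $c_1=6c_0+9$.
\end{proof}

\subsection{Putting things together}\label{sec:together}

\begin{proof}[Proof of Theorem~\ref{thm:few}]
Let $J=O(\log k)$ be the least integer with $(9/10)^J\le1/k$. Set
\[
\kappa=\max\{Jk,\ c_1J^2\},\qquad q=q(s),\qquad d_r=d^{(9/10)^r}\quad(0\le r\le J).
\]
For $r<J$ we have $d_r>d^{1/k}\ge s$, so Definition~\ref{def:gen} and Lemma~\ref{lem:round} apply with degree bound $d_r$. Note also that $\prod_r d_r\le d^{10}$.

\paragraph{The construction.}
Let $\cP_0$ be the list of $q^J$-pieces of $P$. It has $q^{Jk}\le d$ members, each of individual degree less than $d_0$. For $r<J$, let $\cP_{r+1}$ consist of all children of all members of $\cP_r$, formed with degree bound $d_r$. The members of $\cP_{r+1}$ have individual degree less than $d_{r+1}$. Output
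\[
\cH=\bigcup_{r<J}\ \bigcup_{R\in\cP_r}\cH(R),
\]
where $\cH(R)$ is also formed with degree bound $d_r$. The total size is at most $Jd\prod_rd_r^{O(k)}=d^{O(k)}$. There are $J=O(1)$ stages, each taking polynomial time, so the whole computation takes polynomial time.

\paragraph{The analysis.}
Suppose that a nonzero $C$ of size at most $s$ vanishes on $\cH$. Put
\[
L_r=\max_{R\in\cP_r}\size\bigl(R^{\,q^{J-r}}\bigr).
\]
A member of $\cP_J$ has individual degree less than $d^{1/k}$, and hence at most $2^kd$ monomials. So $L_J\le2^kd(kd+1)\le d^3$. For $r<J$, the polynomial $C$ vanishes on $\cH(R)$ for every $R\in\cP_r$. Lemma~\ref{lem:round} with $Q=q^{J-r-1}\le s^J$ therefore gives $L_r\le(s^Jd_r)^{c_1}L_{r+1}$. Multiplying these inequalities,
\[
L_0\le s^{c_1J^2}\cdot d^{10c_1}\cdot d^3\le d^{10c_1+4}.
\]
By Lemma~\ref{lem:pieces}, $\size(P)\le d\,(kd+L_0)\le d^{10c_1+6}$. So we may take $c_2=10c_1+6$.

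For the depth bound, use in the same induction the formulas that Lemma~\ref{lem:round} constructs, starting from sums of monomials for $\cP_J$. They obey the same size bounds, and each of the $J$ rounds adds $D+O(1)$ to the depth.
\end{proof}

\section{Reducing the number of variables to a logarithm}\label{sec:many}

\subsection{Raising the exponent of hardness}

\begin{lemma}\label{lem:amplify}
Under the hypothesis of Theorem~\ref{thm:main}, there are a constant $k'\ge2$, depending only on $k$ and $\varepsilon$, and an explicit family $\{P'_d\}$ of $k'$-variate polynomials of individual degree less than $d$, such that $\size(P'_d)>d^{c_2}$ for all large integers $d$.
\end{lemma}
\begin{proof}
Let $\lambda=\lceil c_2/\varepsilon\rceil$ and $k'=k\lambda$. Write each exponent of $P_{d^\lambda}$ in base $d$, and use a new variable $x_{l,j}$ for the $j$-th digit of the exponent of $x_l$, where $0\le j<\lambda$. Call the result $P'_d$. The substitution $x_{l,j}=x_l^{d^j}$ recovers $P_{d^\lambda}$. It multiplies size by at most $d^{\lambda-1}$ and adds at most $1$ to the depth. Hence $\size(P'_d)\ge d^{\lambda(1+\varepsilon)-(\lambda-1)}>d^{c_2}$.
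\end{proof}

\subsection{One application of the Kabanets--Impagliazzo generator}

\begin{lemma}[Designs \cite{NW94}]\label{lem:nw}
For integers $2\le s<2^m$ there are sets $T_1,\dots,T_s\subseteq[\ell]$, with $\ell=O(m^2/\log s)$, such that $|T_i|=m$ and $|T_i\cap T_j|\le\log s$ for $i\ne j$. They can be constructed in time $\poly(s,2^\ell)$.
\end{lemma}

The next lemma is the argument of \cite{KI04}, applied to each piece of $P$ so that it works in every characteristic.

\begin{lemma}\label{lem:ki}
Fix $k$, let $s$ be large, and let $d$ be the least power of two with $d\ge s^{k+3c_0+4}$. Let $P$ be $k$-variate of individual degree less than $d$, with $\size(P)>d^2$. From $P$ one can compute, in polynomial time, at most $s^k$ polynomial maps $K_\alpha:\F^\ell\to\F^s$ with the following properties.
\begin{enumerate}
\item $\ell=O(\log s)$, and each coordinate of $K_\alpha$ is multilinear.
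\item For every nonzero $s$-variate $C$ of size at most $s$, there is an $\alpha$ with $C\circ K_\alpha\ne0$.
\end{enumerate}
If $C$ has depth $D$, it suffices that $P$ has no formula of size $d^2$ and depth $D+O(1)$.
\end{lemma}
\begin{proof}
Let $q=q(s)$, and let $P_\alpha$ be the $q$-pieces of $P$. Writing exponents in binary turns $P_\alpha$ into a multilinear polynomial $\hat P_\alpha$ in $m=k\log d=O(\log s)$ variables. Take the sets of Lemma~\ref{lem:nw} and put
\[
K_\alpha(\vy)=\bigl(\hat P_\alpha(\vy_{T_1}),\dots,\hat P_\alpha(\vy_{T_s})\bigr).
\]
Item 1 is clear. Suppose that item 2 fails for some $C$, and fix any $\alpha$.

Let $i\ge1$ be the least index such that substituting the first $i$ coordinates of $K_\alpha$ makes $C$ zero. Substitute only the first $i-1$ coordinates, and call the $i$-th variable $v$. Now fix the later variables of $C$, and the variables $y_l$ with $l\notin T_i$, to constants that keep the polynomial nonzero. We obtain a nonzero $A(\vy_{T_i},v)$ that has the root $v=\hat P_\alpha(\vy_{T_i})$ and degree at most $s$ in $v$.

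Each substituted coordinate is now multilinear in at most $\log s$ variables, so it has size at most $s(\log s+1)$. Thus $A$ has size, and hence degree, at most $s^3$. By Theorem~\ref{thm:root}, $\size(\hat P_\alpha^{\,q})\le s^{3c_0+3}$. Substituting back the powers of the original variables gives $\size(P_\alpha^q)\le d\,s^{3c_0+3}$.

This holds for every $\alpha$. So Lemma~\ref{lem:pieces} gives
\[
\size(P)\le s^k\bigl(ks+d\,s^{3c_0+3}\bigr)\le d^2,
\]
a contradiction. The formula we constructed has depth $D+O(1)$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the family $\{P'_d\}$ of Lemma~\ref{lem:amplify}. We may assume that $s$ is large. Apply Lemma~\ref{lem:ki} to the appropriate member of the family, and obtain the maps $K_\alpha:\F^\ell\to\F^s$.

Put $s'=s\cdot2^\ell(\ell+1)=\poly(s)$. For every $C$ of size at most $s$, the polynomial $C\circ K_\alpha$ has size at most $s'$ and has $\ell\le\lfloor\log s'\rfloor$ variables. By adding unused variables, we regard $K_\alpha$ as a map on $\F^{\lfloor\log s'\rfloor}$.

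Apply Theorem~\ref{thm:few} with parameters $k'$, $s'$ and $d=(s')^\kappa$ to $P'_d$. Since $\size(P'_d)>d^{c_2}$, the resulting set $\cH$ hits every nonzero polynomial of size at most $s'$ in $\lfloor\log s'\rfloor$ variables. Therefore $\bigcup_\alpha K_\alpha(\cH)$ hits every nonzero $s$-variate polynomial of size at most $s$. This set is computed in time $\poly(s)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boot}]
Statement 3 implies statement 1 by Theorem~\ref{thm:main}.

Suppose that statement 1 holds, with hitting sets of size at most $s^a$ for an integer $a$. Project them to the first $k=a+1$ coordinates. This gives statement 2 with $\varepsilon=1$.

Suppose that statement 2 holds. We argue as in \cite{HS80,Agr05}. Given a large integer $d$, let $s=\lceil d^{1+\varepsilon/k}\rceil$. The hitting set for size $s$ has $O(d^{k-\varepsilon^2/k})$ points, which is fewer than $d^k$. By solving a homogeneous linear system, we find a nonzero $P_d$ of individual degree less than $d$ that vanishes on it. Then $\size(P_d)>s\ge d^{1+\varepsilon/k}$, which is statement 3.
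\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:depth}]
The derivation of statement 3 from statement 2 applies to formulas of any fixed depth. So we may assume statement 3 for depth $cD$, with $\varepsilon/k$ in place of $\varepsilon$. The proof of Lemma~\ref{lem:amplify} then shows that $P'_d$ has no formula of size $d^{c_2}$ and depth $cD-1$.

Follow the proof of Theorem~\ref{thm:main} for $C$ of depth $D$. Lemma~\ref{lem:ki} needs hardness at depth $D+O(1)$. The formula for $C\circ K_\alpha$ has depth at most $D+2$, so Theorem~\ref{thm:few} needs hardness at depth $O(D\log k')$. Both depths are at most $cD-1$ for a suitable $c=c(k,\varepsilon)$.

Finally, a circuit of constant depth unfolds into a formula of the same depth and polynomial size.
\end{proof}

\section{Roots at linear cost}\label{sec:roots}

It remains to prove Theorem~\ref{thm:root}. As in \cite{BHKS21}, we work with the glued derivatives of the root, which are elements of $K=\F[\vz]$. The decoder in \cite{BHKS21} finds the homogeneous components of its solution one after another. We need them all at once. Replacing the iteration by a closed form is the approach of \cite{BKRRSS25}, who use an identity of Furstenberg. The closed form below is a ratio of two Laurent coefficients, in the spirit of Bernoulli's classical method for finding roots.

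\begin{lemma}\label{lem:ratio}
Let $\rho\ge1$ be an integer, and let $N(t,v)=(v^\rho-\eta(t))\,W(t,v)$, where $\eta\in tK[t]$, $W\in K[t,v]$ and $W(0,0)=1$. Then $U(\tau,v)=N(\tau v^\rho,v)/v^\rho$ is a polynomial with constant term $1$. Write $1/U=\sum_{i,j\ge0}r_{i,j}\tau^iv^j$, and put
\[
F_0(t)=\sum_{i\ge0}r_{i,\rho i}\,t^i,\qquad F_1(t)=\sum_{i\ge1}r_{i,\rho(i-1)}\,t^i .
\]
Then $F_0(0)=1$ and $\eta=F_1/F_0$.
\end{lemma}
\begin{proof}
We have $U=\bigl(1-\eta(\tau v^\rho)/v^\rho\bigr)W(\tau v^\rho,v)$. Since $t$ divides $\eta$, this is a polynomial with constant term $1$. In particular $F_0(0)=r_{0,0}=1$.

The substitution $\tau=tv^{-\rho}$ defines a ring homomorphism from $K[[\tau,v]]$ to $K((v))[[t]]$. By definition, $F_0$ and $F_1$ are the coefficients of $v^0$ and $v^{-\rho}$ in the image of $1/U$. The image of $U$ is $(1-\eta v^{-\rho})W$. Writing $1/W=\sum_{l\ge0}\omega_l(t)v^l$ in $K[[t,v]]$, we see that the image of $1/U$ is
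\[
\Bigl(\sum_{l\ge0}\omega_lv^l\Bigr)\Bigl(\sum_{j\ge0}\eta^jv^{-\rho j}\Bigr).
\]
The second sum converges because $t$ divides $\eta$. Comparing coefficients,
\[
F_0=\sum_{j\ge0}\omega_{\rho j}\,\eta^j,\qquad F_1=\sum_{j\ge1}\omega_{\rho(j-1)}\,\eta^j=\eta F_0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:root}]
Write $A=(v-h)^\mu B$ with $B(\vx,h(\vx))\ne0$. Then $1\le\mu\le s$ and $\deg h\le E$. Choose a point $\va$ with $B(\va,h(\va))\ne0$.

Let $\rho$ be the largest power of $p$ that divides $\mu$, so that $\rho$ divides $q(s)$. The binomial coefficient $\binom\mu\rho$ is nonzero in $\F$. This is clear in characteristic zero, and otherwise it is congruent to $\mu/\rho$ modulo $p$ by Lucas' theorem.

\paragraph{Passing to a univariate problem over $K$.}
Let
\[
g(t)=h(\va+t\vz)-h(\va)=\sum_{i\ge1}\Delta_i(h)(\va)\,t^i\ \in\ tK[t].
\]
Define $A^*(t,v)=A(\va+t\vz,h(\va)+v)$, and define $B^*$ from $B$ in the same way. Then $A^*=(v-g)^\mu B^*$, and $B^*(0,0)$ is a nonzero element of $\F$. By the product rule, the Hasse derivative of $A^*$ of order $\mu-\rho$ in $v$ equals
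\[
(v-g)^\rho\sum_{j=0}^{\mu-\rho}\binom{\mu}{\rho+j}(v-g)^j\,\partial_jB^*,
\]
where $\partial_j$ is the Hasse derivative of order $j$ in $v$. At $t=v=0$ the sum equals $\binom\mu\rho B^*(0,0)$, a nonzero element of $\F$. Divide the derivative by this constant and call the result $N$. Since $(v-g)^\rho=v^\rho-g^\rho$, the polynomial $N$ satisfies the hypothesis of Lemma~\ref{lem:ratio} with $\eta=g^\rho$. Note that $\deg_t\eta\le E^2$.

\paragraph{The computation.}
We start from the values $A^*(t,v)\in K$ at the points $(t,v)$ of a grid in $\F^2$ of side $\lfloor E\rfloor+1$. Each of the following steps is a shallow map.
\begin{enumerate}
\item Compute the coefficients of $A^*$, then of $N$, and then of $U$. These maps are $\F$-linear.
\item Compute $r_{i,j}$ for $i\le E^2$ and $j\le E^3$, by Lemma~\ref{lem:shallow}. This gives $F_0$ and $F_1$ up to degree $E^2$.
\item Compute $F_1/F_0$ up to degree $E^2$, again by Lemma~\ref{lem:shallow}. By Lemma~\ref{lem:ratio}, this gives all coefficients of $\eta$.
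\item Output $\bigl(h(\va)^\rho+\eta(1)\bigr)^{q(s)/\rho}$. Since $\eta(1)=h(\va+\vz)^\rho-h(\va)^\rho$, the output is $h(\va+\vz)^{q(s)}$.
\end{enumerate}
The composition is a formula of size $E^{O(1)}$ and depth $O(1)$ in the starting values. The implied constants are absolute, because elements of $K$ are never split into their coefficients.

Finally, set $\vz=\vx-\va$. Each starting value becomes $A(\va+t(\vx-\va),h(\va)+v)$ for constants $t$ and $v$. This has size $O(\size(A))$, and its depth exceeds that of $A$ by $O(1)$. Proposition~\ref{prop:size} now gives $\size(h^{q(s)})\le E^{O(1)}\size(A)$, with the claimed depth.
\end{proof}

\end{document}
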